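\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cori}{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[A random Lefschetz theorem]{A random Lefschetz theorem and the threshold for connectedness of real complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\RP^n$ be a random Kostlan complete intersection of dimension $m$. We study its topology when the degrees, the dimension and the codimension are all free to grow. We prove a real Lefschetz theorem: for bounded degrees, with high probability $X$ has the homotopy groups of $\RP^n$ up to dimension $m/2-O(\sqrt n\log n)$. We also determine the expected Betti numbers on the exponential scale. One consequence is that the Nazarov--Sodin constant of Kostlan hypersurfaces is $3^{-n^2/4+o(n^2)}$.

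For equations of a common degree $d$ we show that connectedness has a sharp threshold, at
$$m=\sqrt{2n\log_3 d}.$$
With high probability, $X$ is connected above the threshold and has $d^{\,n/2+o(n)}3^{-m^2/4}$ components below it.
\end{abstract}

\maketitle

\section{Introduction}

Let $f_1,\dots,f_k$ be independent Kostlan forms on $\RR^{n+1}$ of degrees $2\le d_1\le\dots\le d_k$, where $1\le k<n$. This means that $f_j$ is a centered Gaussian polynomial with $\EE f_j(x)f_j(y)=(x\cdot y)^{d_j}$. Almost surely
$$X=\{[x]\in\RP^n\,|\,f_1(x)=\dots=f_k(x)=0\}$$
is a smooth manifold of dimension $m=n-k$.

By the Lefschetz hyperplane theorem, the complex zero set is connected and has the homology of projective space below its middle dimension. No such statement holds for every real zero set. However, Lerario and Lundberg \cite{LL} found that for a \emph{fixed number of random quadrics} each Betti number away from the middle is asymptotically one. Their proof uses a spectral sequence that is specific to quadrics. In this paper we show that the phenomenon occurs for all degrees and codimensions, and we locate where it ends.

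Two quantities govern the answer. The first is the class of the complex variety, that is, the degree of its dual:
$$B=D\cdot h_m(\delta_1,\dots,\delta_k),\qquad D=d_1\cdots d_k,\quad \delta_j=d_j-1.$$
Here $h_m$ is the sum of all monomials of degree $m$. For equal degrees $B=d^k(d-1)^m\binom{n-1}{m}$.

The second quantity comes from Random Matrix Theory. Let $G_N$ be an $N\times N$ GOE matrix, with density proportional to $e^{-\tr G^2/4}$, and let $\ind$ denote the number of negative eigenvalues. For $0\le i\le m/2$ set
$$I=I_m(i)=-\log\PP\{\ind G_{m+2}\le i+1\},\qquad \Delta=\sqrt{n+I}\,\log^2n .$$
If $m\to\infty$ and $i/m\to\tau$, then $I/m^2\to\Psi(\tau)$, where $\Psi$ is a known rate function, positive on $[0,\frac12)$, with $\Psi(0)=\frac14\log 3$ (see Section \ref{sec:goe}). Unless we say otherwise, $C$, $c$ and all implied constants are absolute and may change from line to line.

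\subsection*{A random Lefschetz theorem}
The precise form of our first result is Theorem \ref{thm:upper}. It has the following consequence.

\begin{thmA}[Lefschetz theorem]
With probability at least $1-e^{-n}$, the inclusion $X\subset\RP^n$ induces isomorphisms on $\pi_i$ and on $H_i(\,\cdot\,;\mathbb Z)$ for all
$$0\le i\le \frac m2-C\sqrt{n\log n\,\log(nd_k)}.$$
\end{thmA}

For example, the solution set of $0.99\,n$ random quadratic or cubic equations on $S^n$ is connected and simply connected with high probability. In this regime Subag \cite{Su} has studied the concentration of the volume, and the mean Euler characteristic is given by B\"urgisser's formula \cite{Bu}. Kent-Dobias \cite{KD} used the Euler characteristic to propose topological phases for such solution sets, noting that it cannot decide whether they are connected.

\subsection*{Expected Betti numbers}
Fix any field of coefficients and let
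$$b_i^\circ(X)=\dim\ker\big(H_i(X)\to H_i(\RP^n)\big),$$
so that $b_i^\circ\le b_i\le b_i^\circ+1$. Over $\mathbb Z_2$, Poincar\'e duality reduces the study of all Betti numbers to the range $i\le m/2$.

\begin{thmB}[Expected Betti numbers]
Assume that $X$ is not a single quadric. Then for all $0\le i\le m/2$
$$\log\EE\, b_i^\circ(X)=\tfrac12\log B-I_m(i)+O(\Delta).$$
\end{thmB}

As $n\to\infty$ the error is $o(\log B+I)$, provided that some degree is at least three or that $k\ge n^{0.6}$. Since the error does not depend on the degrees, we may also let them tend to infinity first.

That limit was studied by Gayet and Welschinger \cite{GW1,GW2,GW3}, who proved that $\EE b_i(X)$ has order $d^{n/2}$. For hypersurfaces and fixed $i$, the constant in their upper bound is at most $e^{-cn^2}$ (see also \cite{FLL}). The constant in their lower bound, obtained by the barrier method, is $\exp(-2e^{70n})$ times the volume of $\RP^n$. For $i=0$ the limit of $\EE b_0(X)/d^{n/2}$ exists by the work of Nazarov and Sodin \cite{NS}. Theorem B closes the gap between these bounds.

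\begin{cori}[Hypersurfaces of large degree]
Let $k=1$. If $n\to\infty$ and $i/n\to\tau\in[0,\frac12]$, then both
$$\liminf_{d\to\infty}\frac{\EE b_i(X)}{d^{n/2}}\quad\textrm{and}\quad\limsup_{d\to\infty}\frac{\EE b_i(X)}{d^{n/2}}$$
are $\exp(-\Psi(\tau)n^2+o(n^2))$. For fixed $i$ they are $3^{-n^2/4+o(n^2)}$.
\end{cori}

\subsection*{The threshold for connectedness}
A large expectation could be caused by rare events, so Theorem B does not yet tell us when $X$ is disconnected. Our main result describes the typical variety.

\begin{thmC}[Sharp threshold]
Fix $0<\e<1$ and let $n\to\infty$. Let all equations have degree $d$, where $d\ge2$ and $m\geq 1$ depend on $n$ in any way, and put $m_*=\sqrt{2n\log_3d}$.
\begin{enumerate}
\item If $m\ge(1+\e)m_*$, then $X$ is nonempty and connected with probability tending to one.
\item If $m\le(1-\e)m_*$, then with probability tending to one
$$\log b_0(X)=\frac n2\log d-\frac{\log3}{4}m^2+o(n\log d).$$
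\end{enumerate}
\end{thmC}

Thus an intersection of random quadrics stays connected until its dimension drops to about $1.123\sqrt n$. A random hypersurface stays connected until its degree reaches $3^{n/2+o(n)}$.

The threshold has a simple explanation. There are roughly $\sqrt B$ places where $X$ is almost singular. Near each of them $X$ looks like a level set of a GOE quadratic form in $m+1$ variables, and a small component can appear when this form is definite.

The difficulty is that our second moment estimate for these components loses a subexponential factor, so by itself it only produces them with a small probability. Gaussian concentration does not apply directly, because a tiny perturbation destroys a small component. We show instead that a suitable count of them is exponentially close to a polynomial of moderate degree in the coefficients. We then prove that such a polynomial is rarely small.

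\subsection*{Related problems}
The error $\Delta$ hides polynomial factors. For a bounded number of quadrics our results therefore do not recover the narrow window of \cite{LL}, and they do not address the order of the middle Betti numbers conjectured there.

For unequal degrees, Theorem \ref{thm:upper} and Theorem B place the threshold at $\log B=\frac12m^2\log3$, but on the disconnected side they give only the expectation. It would be interesting to extend part (2) of Theorem C to unequal degrees and to higher Betti numbers, and to describe the critical window.

\subsection*{Structure of the paper}
Section \ref{sec:goe} collects estimates on the GOE. Theorem A is proved in Section \ref{sec:lef} and Theorem B in Section \ref{sec:betti}. Section \ref{sec:poly} contains the inequality for Gaussian polynomials, and Section \ref{sec:comp} contains the proof of Theorem C.

\section{The index of a random symmetric matrix}\label{sec:goe}

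We write $\lambda_1<\dots<\lambda_N$ for the eigenvalues of $G_N$. Taken in random order, they have density
\begin{equation}\label{eq:density}
\frac1{\mathcal Z_N}\prod_{a<b}|\lambda_a-\lambda_b|\,e^{-\sum\lambda_a^2/4},\qquad \mathcal Z_N=2^{N(N+7)/4}\prod_{a=1}^N\Gamma(1+a/2).
\end{equation}
The spectral measure of $G_N/\sqrt N$ satisfies a large deviation principle with speed $N^2$ and a good convex rate function \cite{BAG}. We let $\Psi(\tau)$ be the minimum of this function over the measures giving mass at most $\tau$ to $(-\infty,0)$; it is computed in \cite{MNSV}. For $p_N=\PP\{G_N>0\}$ one has \cite{DM,BG}
\begin{equation}\label{eq:dm}
\log p_N=-\Psi(0)N^2+o(N^2),\qquad \Psi(0)=\tfrac14\log3.
\end{equation}
These facts give the limit of $I/m^2$ stated in the Introduction, and the bound $I\le Cm^2$.

We will also use the two inequalities
\begin{equation}\label{eq:pN}
\PP\{G_N\ge N^{-2}\}\ge c\,p_N,\qquad p_{N+1}\ge (N+1)^{-CN}p_N.
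\end{equation}
For the first, translate by $N^{-2}$ times the identity and apply Jensen's inequality. Note that $\EE(\tr G_N\,|\,G_N>0)\le CN^{3/2}$, because conditioning on a cone does not change the law of the Frobenius norm. For the second, border a matrix $G_N\ge N^{-2}$ with a column of norm at most $1/N$ and a corner entry larger than one.

Let $\sigma$ be the semicircle law on $[-2,2]$, and let $U(z)=\int\log|z-t|\,d\sigma(t)$. The function $U$ is Lipschitz on $\mathbb C$. The function $U_*(x)=x^2/4-1/2-U(x)$ is nonnegative on $\RR$ and vanishes on $[-2,2]$. We call
$$\mathcal D_N=\sup_u\big|\#\{a:\lambda_a\le u\sqrt N\}-N\sigma((-\infty,u])\big|$$
the \emph{discrepancy} of the spectrum. The next lemma is a standard energy estimate (compare \cite{MMS}). We include a proof because we need it far into the tail.

\begin{lemma}\label{lem:disc}
For $N\ge2$ and $R>0$,
$$\PP\{\mathcal D_N\ge R\}\le\exp(CN\log N-cR^2/\log N).$$
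\end{lemma}

\begin{proof}
Put $x_a=\lambda_a/\sqrt N$, and let $\nu_a$ be the uniform probability measure on the circle in $\mathbb C$ with center $x_a$ and radius $1/N$. Let $\nu=\sum\nu_a-N\sigma$, and let $\mathcal E=-\iint\log|z-w|\,d\nu\,d\nu\ge0$ be its energy.

By subharmonicity $\iint\log|z-w|\,d\nu_ad\nu_b\ge\log|x_a-x_b|$ for $a\neq b$. For $a=b$ the integral is $-\log N$. Since $\int U d\sigma=-1/4$, expanding $\mathcal E$ gives
$$\sum_{a<b}\log|x_a-x_b|-\frac N4\sum x_a^2\le-\frac38N^2-\frac{\mathcal E}2-N\sum U_*(x_a)+CN\log N.$$
By \eqref{eq:density} and Stirling's formula, the normalizing constant in the variables $x_a$ is $\exp(-\frac38N^2+O(N\log N))$. Integrating, we get $\PP\{\mathcal E\ge s\}\le e^{CN\log N-s/2}$.

For an interval $J\subset[-2,2]$ let $r(x)=\dist(x,\RR\setminus J)$, and consider
$$\varphi(x+iy)=\min\{1,(Nr(x)-1)_+\}\cdot(1-|y|/r(x))_+.$$
Its Dirichlet integral is $O(\log N)$, so $|\int\varphi\, d\nu|\le C\sqrt{\mathcal E\log N}$ by Cauchy--Schwarz. Hence $J$ contains at least $N\sigma(J)-C-C\sqrt{\mathcal E\log N}$ of the $x_a$. Applying this to $[-2,u]$ and $(u,2]$ gives $\mathcal D_N\le C+C\sqrt{\mathcal E\log N}$.
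\end{proof}

We now show that, once the index is prescribed, it costs little to put two eigenvalues very close to zero.

\begin{lemma}\label{lem:two}
There is an absolute constant $C_1$ such that the following holds with $\eta=n^{-C_1}$. Let $0\le i\le m/2$, and let $W_1<W_2$ be intervals in $[-\eta/2,\eta/2]$. With probability at least
$$|W_1||W_2|\dist(W_1,W_2)\,e^{-I-C\Delta},$$
the spectrum of $G_{m+2}$ satisfies $\lambda_{i+1}\in W_1$, $\lambda_{i+2}\in W_2$, and $\eta\le|\lambda_a|\le1/\eta$ for all other $a$.
\end{lemma}

\begin{proof}
Let $N=m+2$, let $\Lambda$ be a large fixed power of $n$, and let $\eta=\Lambda^{-3}$. By definition $\PP\{\lambda_{i+2}>0\}=e^{-I}$.

Suppose that $i\ge1$. The ordered spectrum has a log-concave density, so $t\mapsto\PP\{\lambda_i>t\}$ is log-concave by Pr\'ekopa's theorem. This function is at least $3/4$ at $-\Lambda$, and at most $1/2$ at $0$ by the symmetry $G\mapsto -G$. Therefore $\PP\{0<\lambda_i\le\eta\}\ge c\Lambda^{-4}\PP\{\lambda_i>0\}$, and so
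$$\PP\{\lambda_i\le\eta,\ \lambda_{i+2}>0\}\ge c\Lambda^{-4}e^{-I}.$$
With $\lambda_0=-\infty$ this also holds for $i=0$.

Let $R=C\sqrt{n+I}\log n$ with $C$ large. By Lemma \ref{lem:disc} and the bound $\PP\{\|G_N\|>\Lambda\}\le e^{-c\Lambda^2}$, at least half of this probability remains if we also require $\mathcal D_N\le R$ and $\|G_N\|\le\Lambda$. Let $\mathcal O$ be the set of values that $\hat\lambda=(\lambda_a)_{a\ne i+1,i+2}$ takes on the resulting event.

Write the density of the ordered spectrum as
$$w(\hat\lambda)\,\pi(\lambda_{i+1})\,\pi(\lambda_{i+2})\,|\lambda_{i+2}-\lambda_{i+1}|,\qquad \pi(u)=e^{-u^2/4}\prod_{a\ne i+1,i+2}|u-\lambda_a|.$$
For $|u|\le \Lambda$, truncate $t\mapsto\log|u-t|$ below at $\log(\eta/2)$ and above at $\log(3\Lambda)$. The result has total variation $O(\log n)$. So if $\hat\lambda$ lies in $[-2\Lambda,2\Lambda]$ and has discrepancy $O(R)$, then
\begin{equation}\label{eq:pi}
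\log\pi(u)\le c_N-NU_*(u/\sqrt N)+O(\Delta),\qquad c_N=\tfrac N2(\log N-1).
\end{equation}
Equality holds in \eqref{eq:pi} when $u$ is at distance at least $\eta/2$ from $\hat\lambda$. Integrating the inequality over $\lambda_{i+1}$ and $\lambda_{i+2}$ gives $e^{2c_N}\int_{\mathcal O}w\ge e^{-I-C\Delta}$.

Now translate $\mathcal O$, moving the first $i$ coordinates by $-2\eta$ and the others by $\eta$. The Vandermonde factor in $w$ does not decrease, and the Gaussian factor changes by a bounded ratio. The new coordinates satisfy $\eta\le|\lambda_a|\le1/\eta$, exactly $i$ of them are negative, and the discrepancy is still $O(R)$. By the case of equality in \eqref{eq:pi}, $\pi\ge e^{c_N-C\Delta}$ on $W_1\cup W_2$. Integrating over the translated set and over $W_1\times W_2$ proves the lemma.
\end{proof}

\section{Critical points and the Lefschetz theorem}\label{sec:lef}

\begin{thm}\label{thm:upper}
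Up to homotopy, $\RP^n$ is almost surely obtained from $X$ by attaching finitely many cells. For $0\le i\le m/2$, the expected number of these cells having dimension at most $i+1$ is at most $\sqrt B\,e^{-I+C\Delta}$.
\end{thm}

We follow the Morse-theoretic proof of the complex theorem \cite{AF,Bott}, adding one equation at a time. In the complex case the Hessians are forced to have large index. Here they have large index with high probability.

\subsection{A Kac--Rice formula}
Fix $x\in S^n$. For $y\perp x$ we have
$$f_j(x+y)=f_j(x)+\sqrt{d_j}\,a_j\cdot y+\tfrac12\sqrt{d_j\delta_j}\,H_j(y,y)+\cdots$$
The terms are independent, $f_j(x)$ and $a_j$ are standard Gaussian, and $H_j$ is distributed as $G_n$.

Let $Y\subset S^n$ be the zero set of $f_1,\dots,f_{k-1}$. Let $A$ be the matrix with rows $a_1,\dots,a_{k-1}$, and let $T=\ker A$. A point $x\in Y$ is critical for $f_k|_Y$ when $a_k=\sum_{j<k}c_ja_j$ for some $\mathbf c=(c_j)$. At such a point we set
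$$\varsigma^2=\delta_k+\sum_{j<k}\delta_jc_j^2,\qquad\omega=\frac{\varsigma}{\sqrt{d_k}},\qquad u=\frac{f_k(x)}\omega,\qquad H=\frac{\sqrt{\delta_k}H_k-\sum_{j<k} c_j\sqrt{\delta_j}H_j}{\varsigma}.$$
The Hessian of $f_k|_Y$ at $x$ is $d_k\omega(H|_T-u)$. Notice that $\omega^2\ge1/2$.

Finally, for a standard Gaussian vector $g\in\RR^k$ let
$$Q=\sum_{j\le k}\delta_jg_j^2,\qquad \mathcal S_r=\frac{\EE Q^{r/2}}{\EE|g_1|^r},\qquad \mathcal M=\frac{2\sqrt{2D}}{d_k}\mathcal S_{m+2}.$$

\begin{prop}\label{prop:kr}
Let $\mathcal P$ be a rotation invariant property of the pair $(x,f)$. The expected number of critical points of $f_k|_Y$ with property $\mathcal P$ is
$$\mathcal M\cdot\EE\sum_{a=1}^{m+2}e^{-(\omega^2/2-1/4)\lambda_a^2}\ \PP\big\{\mathcal P\,\big|\,\mathbf c,\ u=\lambda_a,\ \operatorname{spec}H|_T=\{\lambda_b\}_{b\ne a}\big\}.$$
Here $\lambda$ is the spectrum of $G_{m+2}$. Independently of it, $c_j=g_j/|g_k|$, where the law of $g$ is weighted by $Q^{(m+2)/2}$.

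In the conditional probability, $AA^T$ is a Wishart matrix with $n+2$ degrees of freedom and covariance $(1+\mathbf c\mathbf c^T)^{-1}$. The $H_j$ are conditioned only on the spectrum of $H|_T$, and the terms of higher order are unconditioned.
\end{prop}

\begin{proof}
Put $N=m+1$. We apply the Kac--Rice formula \cite[Ch. 6]{AW} to $f_k|_Y$ for fixed $Y$, and then to integrals over $Y$. The expected volume of $Y$ is $\sqrt{D/d_k}\,|S^N|$, and the second step weights the law of $A$ by $(\det W)^{1/2}$, where $W=AA^T$.

At a critical point, $a_k$ is standard Gaussian in $T^\perp$. Hence $(W,\mathbf c)$ has density proportional to
$$(\det W)^{(n+2-k)/2}\exp\big(-\tfrac12\tr W(1+\mathbf c\mathbf c^T)\big).$$
This gives the law of $W$ given $\mathbf c$. It also shows that $\mathbf c$ has density proportional to $(1+|\mathbf c|^2)^{-(n+2)/2}$, which is the law of $(g_j/\chi_{m+3})_{j<k}$ for an independent chi variable $\chi_{m+3}$.

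Given these variables, $H|_T$ is distributed as $G_N$. The gradient of $f_k|_Y$ has density $(2\pi d_k)^{-N/2}$ at zero. So the required number is
$$\frac{\sqrt D}{d_k}\,\frac{|S^N|}{(2\pi)^{(N+1)/2}}\ \EE\Big[\varsigma^{N+1}\int_\RR e^{-\omega^2u^2/2}\,|\det(H|_T-u)|\,\mathbf 1_{\mathcal P}\,du\Big].$$

As in \cite{Fy,ABC,LL}, we regard $u$ as an additional eigenvalue. By \eqref{eq:density}, the measure $e^{-u^2/4}|\det(G_N-u)|\,du\,d\PP$ describes the spectrum of $G_{N+1}$ summed over a marked eigenvalue, multiplied by
$$\frac{\mathcal Z_{N+1}}{(N+1)\mathcal Z_N}=2^{N/2+1}\Gamma\Big(\frac{N+1}2\Big)=\frac{4\sqrt\pi\,(2\pi)^{N/2}}{|S^N|}.$$
Finally, the law of $\chi_{m+3}$ is that of $|g_k|$ weighted by $|g_k|^{m+2}$, and $|g_k|\varsigma=\sqrt Q$ when $c_j=g_j/|g_k|$. This produces the factor $\mathcal S_{m+2}$ and the stated law of $\mathbf c$.
\end{proof}

If the law of $g$ is weighted by $Q^{r/2}$, then
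\begin{equation}\label{eq:tilt}
|g|^2\sim\chi^2_{k+r}\qquad\textrm{and}\qquad\PP\{|g_k|\le t\}\le t,
\end{equation}
because the weight is homogeneous and increases with $|g_k|$.

\begin{lemma}\label{lem:sqrt}
$\mathcal M=n^{O(1)}\sqrt B$.
\end{lemma}

\begin{proof}
Let $r\le n+2$. Clearly $\delta_kh_r\le h_{r+1}\le k\delta_kh_r$. Since $\delta_kg_k^2\le Q\le\delta_k|g|^2$, \eqref{eq:tilt} gives $\mathcal S_{r+1}=n^{O(1)}\sqrt{\delta_k}\,\mathcal S_r$. It is therefore enough to prove that $\mathcal S_{2r}^2=n^{O(1)}h_{2r}$.

Let $\alpha_r$ be the coefficient of $t^r$ in $\prod_j(1-\delta_jt)^{-1/2}=\EE e^{tQ/2}$. Then $\alpha_r=4^{-r}\binom{2r}r\mathcal S_{2r}$. Squaring the series gives $\alpha_r^2\le h_{2r}$.

For the reverse inequality, let $\beta_r$ be the coefficient of $t^r$ in the product of $(1-\delta_jt)^{-1}$ over $j=k,k-2,k-4,\dots$ This sequence is log-concave, being a convolution of geometric sequences. Because the $\delta_j$ increase,
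$$h_{2r}\le\sum_s\beta_s\beta_{2r-s}\le(2r+1)\beta_r^2.$$
For the same reason $\beta_r$ is at most the coefficient of $t^r$ in $(1-\delta_kt)^{-1}\prod_{j<k}(1-\delta_jt)^{-1/2}$. That coefficient is at most $(2r+1)\alpha_r$, since $4^{-s}\binom{2s}s\ge1/(2s+1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}
Let $X_l\subset\RP^n$ be defined by the first $l$ equations, and let $B_l$ be its class. The function $f_l^2/|x|^{2d_l}$ on $X_{l-1}$ vanishes nondegenerately along $X_l$. By Sard's theorem its other critical points are almost surely nondegenerate. So $X_{l-1}$ is obtained from $X_l$ by attaching one $j$-cell for each such point of index $j$.

By the symmetry $f_l\mapsto-f_l$, the expected number of these cells equals the expected number of critical points on the sphere with index $j$ and $u>0$. We apply Proposition \ref{prop:kr} to the first $l$ equations. Since $\omega^2\ge1/2$, this number is at most
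$$n^C\sqrt{B_l}\ \PP\{\ind G_{n-l+2}\le j\}.$$
The inequality $h_{r+1}\le n\delta_lh_r$ in the variables $\delta_1,\dots,\delta_l$ gives $B_{l-1}\le nB_l$. Writing $l=k-t$, the expected number of cells of dimension at most $i+1$ is thus bounded by
$$n^C\sqrt B\,\sum_{t=0}^{k-1}n^{t/2}\,\PP\{\ind G_{m+2+t}\le i+1\}.$$
By interlacing, every probability in this sum is at most $e^{-I}$. The event in question also forces $\mathcal D_{m+2+t}\ge t/2$. So for $t\ge C\sqrt{n+I}\log n$, Lemma \ref{lem:disc} bounds its probability by $n^{-t}e^{-I}$. The sum is therefore at most $e^{-I+C\Delta}$.\qed

\subsection{Proof of Theorem A}
If no cell has dimension at most $i+1$, the pair $(\RP^n,X)$ is $(i+1)$-connected. The inclusion is then an isomorphism on homotopy and homology up to dimension $i$. Lemma \ref{lem:disc} gives
$$I\ge c(m/2-i)^2/\log n-Cn\log n.$$
We also have $\log B\le n\log(2d_k)$ and $C\Delta\le I/2+C'n$. Now apply Theorem \ref{thm:upper} and Markov's inequality, with the largest $i$ in the stated range.\qed

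\section{Betti numbers and cusps}\label{sec:betti}

Since $b_i^\circ(X)\le\dim H_{i+1}(\RP^n,X)$, the upper bound in Theorem B follows from Theorem \ref{thm:upper}. It remains to prove the lower bound.

\begin{thm}\label{thm:lower}
If $X$ is not a single quadric and $0\le i\le m/2$, then $\EE b_i^\circ(X)\ge\sqrt B\,e^{-I-C\Delta}$.
\end{thm}

\subsection{Homology near a cusp: a deterministic lemma}

\begin{lemma}\label{lem:cusp}
Let $K\ge2$ and $0<\epsilon\le K^{-C_2}$, where $C_2$ is a large absolute constant. Let $h$ be a smooth function on the ball of radius $1/K$ in $\RR^{m+1}$. Suppose that zero is a regular value of $h$, that its derivatives of order at most four have norm at most $K$, and that:
\begin{itemize}
\item $dh(0)=0$ and $-\epsilon^4\le h(0)<0$;
\item the Hessian at $0$ has $i$ eigenvalues below $-1/K$, $m-i$ eigenvalues above $1/K$, and one eigenvalue $\lambda\in[\epsilon,3\epsilon]$;
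\item a unit eigenvector $e$ for $\lambda$ satisfies $|\partial_e^3h(0)|\ge1/K$.
\end{itemize}
Then $h$ has at most two critical points in the ball of radius $\epsilon^{1/3}$. In the ball of radius $\epsilon^{1/2}$, the hypersurface $\{h=0\}$ contains closed oriented submanifolds of dimensions $i$ and $m-i$ with intersection number $\pm1$. Both have trivial normal bundle and both bound in that ball.
\end{lemma}

\begin{proof}
Use coordinates $(s,y)\in\RR e\oplus e^\perp$, with the sign of $e$ chosen so that $\vartheta=\partial_e^3h(0)>0$. By the implicit function theorem, the equation $\partial_yh=0$ defines a curve $y(s)$ in a ball of radius $K^{-C}$, with $y(0)=y'(0)=0$. The function $h(s,y(s))$ has third derivative $\vartheta$ at zero and fourth derivative at most $K^C$. The first claim now follows from Rolle's theorem.

Put $s=3\lambda t/\vartheta$ and $a=9\lambda^3/(2\vartheta^2)$. Choose linear coordinates $(y_-,y_+)\in\RR^i\times\RR^{m-i}$ on $e^\perp$ in which the quadratic part of $h(0,\cdot)$ is $a(|y_+|^2-|y_-|^2)$. On the box $|t|\le2$, $|y_\pm|\le1$ we have $|s|\le K^C\epsilon$ and $|y|\le K^C\epsilon^{3/2}$. There Taylor's formula gives
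$$h/a=t^2+t^3-|y_-|^2+|y_+|^2+O(K^C\epsilon^{1/2}).$$
Consider the discs
\begin{align*}
D_-&=\{-2\le t\le0,\ |y_-|\le1,\ y_+=0\},\\
D_+&=\{-\tfrac12\le t\le1,\ y_-=0,\ |y_+|\le1\}.
\end{align*}
The formula shows that $h>0$ on $\partial D_+$, and that $h<0$ on $\partial D_-$ away from the face $t=0$. On that face $h$ is concave, with a critical point at the origin, so $h\le h(0)<0$.

The two discs meet transversally along a segment, and $h$ has opposite signs at its ends. After small generic translations, the discs cut $\{h=0\}$ in the required submanifolds. Their intersection number is the signed count of the zeros of $h$ on the segment, which is $\pm1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}
Near a critical point $x$ of $f_k|_Y$ we use the chart $y\mapsto[x+y/\sqrt{d_k}]$, $y\perp x$. Set
\begin{align*}
F_j(y)&=\sqrt{d_k/d_j}\ f_j(x+y/\sqrt{d_k})\qquad (j<k),\\
F_k(y)&=(1+|y|^2/d_k)^{-d_k/2}f_k(x+y/\sqrt{d_k}).
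\end{align*}
In this chart $Y=\{F_1=\dots=F_{k-1}=0\}$, and $dF_j(0)=a_j$. On $Y$ the function $f_k/\omega$ agrees with
$$L=\omega^{-1}\Big(F_k-\sum_{j<k}c_jF_j\Big)=u+\tfrac12(H-u)(y,y)+O(|y|^3).$$
Write $Y$ locally as a graph over $T$, and let $h$ be the function on $T$ induced by $L$.

In Proposition \ref{prop:kr} we keep only the term $a=i+1$. We restrict it to the event of Lemma \ref{lem:two}, with $W_1=[-\epsilon^4,0)$ and $W_2=[\epsilon,2\epsilon]$, where $\epsilon\leq\eta/4$ will be chosen below. For $K\geq 2/\eta$ this gives the first two hypotheses of Lemma \ref{lem:cusp}. We claim that, given such a spectrum, the remaining hypotheses hold with probability at least $1/2$, with $K=n^C$ independent of $\epsilon$.

\emph{Derivatives.} Each of the following bounds holds with probability at least $0.99$.
\begin{itemize}
\item $|\mathbf c|+\omega\le n^C$, by \eqref{eq:tilt}.
\item $\|A\|+\|(AA^T)^{-1}\|\le n^C$, by the formulas for the mean of a Wishart matrix and of its inverse.
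\item $\max\|H_j\|\le n^C$. Indeed, the conditional mean of $H_j$ given $H|_T$ has norm at most $\|H|_T\|\le1/\eta$, and conditioning decreases the covariance.
\item The terms of degree $r\ge3$ in the polynomials $\sqrt{d_k/d_j}\,f_j(x+y/\sqrt{d_k})$, $j\le k$, have total $C^4$ norm at most $n^C$ on $|y|\le1/n$. Indeed, each is a Kostlan form in $n$ variables times a scalar at most $1/\sqrt{r!}$, and such a form has expected Bombieri norm at most $n^{r/2}$.
\end{itemize}
By the implicit function theorem, $h$ is then defined on a ball of radius $n^{-C}$ and has $C^4$ norm at most $n^C$.

\emph{The cubic term.} Since $dL(0)=0$, we have
$$\partial_e^3h(0)=D^3L(0)(e,e,e)+3H(e,w),$$
where $w\perp T$ is defined by $a_j\cdot w=-\sqrt{\delta_j/d_k}\,H_j(e,e)$ for $j<k$.

If $d_k\ge3$, the cubic part of $f_k$ contributes an independent Gaussian summand with standard deviation at least $c/\omega$.

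Otherwise all the equations are quadrics and $k\ge2$. Given $H|_T$, the variable $H_1(e,e)$ is Gaussian with variance $2(1-c_1^2/\varsigma^2)\ge2/\varsigma^2$. So $|w|\ge n^{-C}$ outside an event of probability $0.05$. Given all the restrictions $H_j|_T$, the variable $H(e,w)$ is Gaussian with variance $|w|^2$, and it is independent of $D^3L(0)$.

In both cases $|\partial_e^3h(0)|\ge n^{-C}$ with probability at least $0.9$. This proves the claim.

\emph{Conclusion.} Take $\epsilon=K^{-C_2}$, and call a critical point \emph{good} if the bounds above and the hypotheses of Lemma \ref{lem:cusp} hold there. At such points the exponential factor in Proposition \ref{prop:kr} is at least $1/2$. By Lemmas \ref{lem:two} and \ref{lem:sqrt}, the expected number of good points is at least $\sqrt B\,e^{-I-C\Delta}$.

By the first claim of Lemma \ref{lem:cusp}, the ball of radius $\epsilon^{1/2}$ around a good point of $\RP^n$ meets at most one other such ball. We can therefore choose pairwise disjoint balls around at least half of the good points of $\RP^n$. Each chosen ball gives a class in the kernel of $H_i(X)\to H_i(\RP^n)$, and a class in $H^i(X)$ defined by the cooriented submanifold of dimension $m-i$. The matrix of pairings is diagonal with entries $\pm1$, so the homology classes are independent.\qed

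\section{Small values of Gaussian polynomials}\label{sec:poly}

The following inequality turns a rough second moment bound into a lower bound that holds with high probability. It does not depend on the number of variables.

\begin{prop}\label{prop:poly}
Let $F$ be a polynomial of degree at most $q$ in a standard Gaussian vector. Assume that $\EE F=1$ and $\EE F^2\le e^S$, where $2\le S\le q$. Then
$$\PP\big\{|F|\le\exp(-C\sqrt{qS}\log q)\big\}\le C(e^{-S}+q^{-1}).$$
\end{prop}

We use Kane's strong anticoncentration inequality \cite[Lemma 9]{Ka}: if $P$ has degree at most $q$ and $x,y$ are independent standard Gaussian vectors, then
$$\PP\{|P(x)|<t|\partial_yP(x)|\}\le Cq^2t.$$
Its iteration over successive derivatives is also due to Kane; see \cite{OST}. The selection of good points by a Bernstein inequality follows an idea of Kovrijkine \cite{Ko}.

\begin{proof}
All norms of tensors are Hilbert--Schmidt norms. Outside an event of probability $C(e^{-S}+q^{-1})$, the point $x$ has the following three properties.

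(a) $\|\nabla^jF(x)\|\le e^S(2\sqrt q)^j$ for all $j$. This follows from Markov's inequality, since the Hermite expansion gives $\EE\|\nabla^jF\|^2\le q^je^S$.

(b) There is a vector $h$ with $|h|\le R=C\sqrt S$ and $|F(x+h)|\ge1/2$. Indeed, $\PP\{|F|\ge1/2\}\ge e^{-S}/4$ by Cauchy--Schwarz, and we apply Gaussian concentration to this set.

(c) $\|\nabla^{j+1}F(x)\|\le q^4\|\nabla^jF(x)\|$ for all $j$. To see this, let $P=\langle\nabla^jF,\Gamma\rangle$, where $\Gamma$ is an independent standard Gaussian tensor. For fixed $x$, the Paley--Zygmund and Markov inequalities show that
$$|\partial_yP(x)|\ge\tfrac12\|\nabla^{j+1}F(x)\|\quad\textrm{and}\quad|P(x)|\le C\|\nabla^jF(x)\|$$
hold together with probability at least $c$. By Kane's inequality, (c) fails for a given $j<q$ with probability $O(q^{-2})$.

Now expand $F(x+h)$ at $x$. We use (c) for the terms of order at most $j_1=\lceil20R\sqrt q\,\rceil$ and (a) for the others:
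$$\frac12\le q^{4j_1}e^R|F(x)|+e^S\sum_{j>j_1}\frac{(2R\sqrt q)^j}{j!}.$$
Since $j_1\ge20S$, the last term is at most $e^S(e/10)^{j_1}\le1/4$. The proposition follows.
\end{proof}

\section{Connected components}\label{sec:comp}

In this section all the degrees equal $d$, and $\ell=n\log d$. Then $\log B=\ell+O(m\log n)$.

Suppose that $m\ge(1+\e)m_*$ and $i=0$. Then $\Delta=o(m^2)$, and the bound in Theorem \ref{thm:upper} tends to zero. This proves part (1) of Theorem C.

From now on $m\le(1-\e)m_*$, so $m=O(\sqrt\ell)$. The upper bound in part (2) follows from Theorem \ref{thm:upper} and Markov's inequality. Put $p=p_{m+1}$. By \eqref{eq:dm}, for large $n$,
\begin{equation}\label{eq:margin}
\log\frac1p=\frac{\log3}4m^2+o(\ell)\le(1-\e)\frac{n-1}2\log d.
\end{equation}
So it remains to prove the following.

\begin{thm}\label{thm:typical}
With probability tending to one, $b_0(X)\ge d^{n/2}p\,e^{-o(\ell)}$.
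\end{thm}

By passing to subsequences, we may assume that either $d\to\infty$ or $d$ is fixed. Constants may now depend on $\e$, and on $d$ when it is fixed. If $d$ is fixed, then $m=O(\sqrt n)$ and $k\sim n$.

\subsection{Seeds of components}
Write $f=(f_1,\dots,f_k)$, and let $P_E$ denote the orthogonal projection onto a subspace $E$. For $z=(x,\mu)\in S^n\times S^{k-1}$ define
\begin{gather*}
u_z=\mu\cdot f(x),\qquad \xi_z=\Big(\frac{D(\mu\cdot f)(x)|_{x^\perp}}{\sqrt d},\ P_{\mu^\perp}f(x)\Big),\\
A_z=\frac{P_{\mu^\perp}Df(x)|_{x^\perp}}{\sqrt d},\qquad H_z=\frac{D^2(\mu\cdot f)(x)|_{x^\perp}}{\sqrt{d(d-1)}}.
\end{gather*}
These four objects are independent. The first three have standard Gaussian entries, and $H_z$ is distributed as $G_n$. The space $V_z=\ker A_z$ has dimension $m+1$.

Let $\eta=\ell^{-C_3}$, with $C_3$ a large constant. We call $z$ a \emph{seed} if:
\begin{itemize}
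\item[(S1)] $-2\eta\le u_z\le-\eta$ and $|\xi_z|\le\eta$;
\item[(S2)] $\det A_zA_z^T\ge(k-1)!/4$, $\ \tr(A_zA_z^T)^{-1}\le4n$, and $H_z|_{V_z}\ge n^{-2}$.
\end{itemize}
We have $\EE(\det A_zA_z^T)^{-1}\le1/(k-1)!$ and $\EE\tr(A_zA_z^T)^{-1}=(k-1)/m$. Together with \eqref{eq:pN}, this gives $\PP(\mathrm{S2})\ge cp$.

Let $\alpha_z$ and $\chi_z$ be the indicators of (S1) and (S2), each divided by its probability. Put
$$\phi_z=\alpha_z\chi_z,\qquad Z=\int\phi_z\,dz,$$
where $dz$ is the uniform probability measure. Thus $\EE Z=1$.

\begin{lemma}\label{lem:seeds}
With probability tending to one, $b_0(X)\ge Z\,d^{n/2}p\,e^{-o(\ell)}$.
\end{lemma}

\begin{proof}
Let $F(y)=f(x+y/\sqrt d)$ for $y\perp x$ with $|y|\le1$. The derivatives of $\mu\cdot F$ of order at most three, in unit directions, have bounded variance. As elements of $L^2$ they are $d^C$-Lipschitz functions of $x$, $\mu$, $y$ and the directions, which make up $O(n)$ parameters. By Dudley's entropy bound their expected supremum is $O(\sqrt\ell)$. So we may assume that they are all at most $\ell$.

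Let $z$ be a seed. Near $0$ the set $\{P_{\mu^\perp}F=0\}$ is a graph $v+w(v)$ over $V_z$, with $|w(v)|\le\ell^C(\eta+|v|^2)$. On this graph $\mu\cdot F$ is at most $-\eta+\ell^C\eta^2<0$ at $v=0$. It is at least $cn^{-2}\eta^{2/3}-\ell^C\eta>0$ on the sphere $|v|=\eta^{1/3}$. Hence the ball $|y|\le2\eta^{1/3}$ contains a component of $X$.

We now bound the volume of the seeds $z'=(x',\mu')$ that give the same component. Up to sign, $x'$ corresponds to a point $y$ with $|y|\le C\eta^{1/3}$. By Euler's identity, (S1) at $z'$ gives $|F(y)|\le4\eta$ and
$$\big|\big(D(\mu'\cdot F)(y),\ P_{\mu'^\perp}F(y)\big)\big|\le\eta(1+C|y|).$$
Put $\beta=P_{\mu^\perp}\mu'$. The first entry above is $A_z^T\beta+O(\ell\eta^{1/3})$, so $|\beta|\le\ell^C\eta^{1/3}$. After possibly changing the sign of $\mu'$, Taylor's formula gives
$$|\xi_z+M(y,\beta)|\le\eta+\ell^C(\eta^2+|y|^2+|\beta|^2),\qquad M=\begin{pmatrix}\sqrt{1-1/d}\,H_z&A_z^T\\A_z&0\end{pmatrix}.$$
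By (S2) we have $\|M^{-1}\|\le\ell^C$ and
$$|\det M|=\det(A_zA_z^T)\det\big(\sqrt{1-1/d}\,H_z|_{V_z}\big)\ge(k-1)!\,n^{-Cm}.$$
It follows first that $|(y,\beta)|\le\ell^C\eta$, and then that $|\xi_z+M(y,\beta)|\le\eta(1+1/n)$. So these seeds fill a volume at most $Cd^{-n/2}v_\eta/|\det M|$, where $v_\eta$ is the volume of the $\eta$-ball in $\RR^{n+k-1}$.

The total volume of the seeds is at least
$$cZ\,|S^n||S^{k-1}|(2\pi)^{-(n+k)/2}\,\eta\, v_\eta\,p\ \ge\ \frac{Z\,v_\eta\,p}{\ell^{C}\sqrt{n!\,k!}}.$$
Dividing, and using $n!/k!\le n^m=e^{o(\ell)}$, we obtain the lemma.
\end{proof}

\subsection{Pairs of seeds}
For a pair $z,z'$ we write
$$\rho=x\cdot x',\qquad\nu=\mu\cdot\mu',\qquad\Sigma=1+\rho^2+\dots+\rho^{2d-2}.$$
Let $\Phi=\log\Sigma$ if $d\to\infty$, and let $\Phi=\rho^2+\nu^2$ if $d$ is fixed.

\begin{prop}\label{prop:pairs}
Let $S=\ell^{0.95}$. For large $n$ and every function $\kappa(\rho,\nu)\ge0$,
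$$\iint\kappa\ \EE(\phi_z\phi_{z'})\,dz\,dz'\le e^S\sup_{\rho,\nu}\big(\kappa\, e^{-cn\Phi}\big).$$
In particular $\EE Z^2\le e^S$.
\end{prop}

For a generic pair let $\U=\{x,x'\}^\perp$ and $\W=\{\mu,\mu'\}^\perp$. Their dimensions are $n-1$ and $a=(k-2)_+$. We single out three blocks of the data at $z$:
$$\zeta=\Big(\frac{D(\mu\cdot f)(x)|_\U}{\sqrt d},\ P_\W f(x)\Big),\qquad A_0=P_\W A_z|_\U,\qquad H_0=H_z|_\U.$$
Primes denote the same objects at $z'$.

Expand $f$ according to the degree in the variables of $\U$ and the splitting $\RR^k=\W\oplus\W^\perp$. This shows that $(A_0,A_0')$ and $(H_0,H_0')$ are independent of each other and of all the other entries of the data at $z$ and $z'$. It also shows that, within each pair of blocks, only corresponding entries are correlated. The correlations are $\nu\rho^{d-1}$ and $\rho^d$ for the two parts of $\zeta$, $\rho^{d-1}$ for $A_0$, and $\nu\rho^{d-2}$ for $H_0$.

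For small $d$ the last correlation is too strong for our purposes. The next lemma compensates for this: the two Hessians are restricted to almost orthogonal subspaces.

\begin{lemma}\label{lem:orth}
Fix $d$ and $\theta_0>0$, and let $|\rho|\le1-\theta_0$. Outside an event of probability $e^{-cn^{1.2}}$, which depends only on $(A_0,A_0')$, there is a subspace $V_1\subset\ker A_0$ of codimension at most $n^{0.4}$ such that $\|P_{V_1}P_{\ker A_0'}\|\le Cn^{-0.1}$.
\end{lemma}

\begin{proof}
Write $A_0'=\rho^{d-1}A_0+s\Gamma$, where $s\ge c$ and $\Gamma$ is an independent Gaussian matrix. Let $V_0=\ker A_0$, which has dimension $m+1$, and let $A_1=A_0'|_{V_0^\perp}$. Put $j=\lceil n^{0.8}\rceil$, and let $P$ be the projection onto the $j$ lowest eigenvectors of $A_1A_1^T$.

Szarek \cite{Sz} proved that for $r\le N/2$ the $r$-th smallest singular value of an $N\times N$ standard Gaussian matrix is at most $Cr/\sqrt N$, except with probability $Ce^{-cr^2}$. We apply this to a maximal square submatrix of $A_0'$, with $r=j+m+1$. Interlacing and the inequality $A_1A_1^T\le A_0'A_0'^T$ then give $\|PA_1\|\le Cj/\sqrt n$.

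Given $A_0$ and $A_1$, the matrix $\Gamma_1=P\Gamma|_{V_0}$ is standard Gaussian of size $j\times(m+1)$. With probability at least $1/2$ all its singular values exceed $0.9\sqrt j$. If more than $n^{0.4}$ of them are below $\sqrt j/2$, then by the Hoffman--Wielandt inequality $\Gamma_1$ is at Frobenius distance at least $0.4\,n^{0.6}$ from that event. By Gaussian concentration this has probability at most $e^{-cn^{1.2}}$.

Let $V_1$ be spanned by the right singular vectors of $\Gamma_1$ with singular value at least $\sqrt j/2$. Take a unit vector $v+w\in\ker A_0'$, with $v\in V_0$ and $w\perp V_0$. Then $s\Gamma_1v=-PA_1w$, and so
$$|P_{V_1}v|\le2|\Gamma_1v|/\sqrt j\le C\sqrt{j/n}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pairs}]
The vector $\zeta$ omits at most three coordinates of $(u_z,\xi_z)$. Bounding the density of $(\zeta,\zeta')$ by its maximum, we get
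$$\frac{\PP\{|\zeta|\le\eta,\ |\zeta'|\le\eta\}}{\PP(\mathrm{S1})^2}\le\ell^C(1-\rho^{2d})^{-a/2}(1-\nu^2\rho^{2d-2})^{-(n-1)/2}.$$
The angles $\arccos\rho$ and $\arccos\nu$ have joint density at most $n^2(1-\rho^2)^{(n-1)/2}(1-\nu^2)^{a/2}$. (If $k=1$, then $\nu=\pm1$ and there is only one angle.) We have
$$\frac{1-\rho^2}{1-\rho^{2d}}=\frac1\Sigma,\qquad\frac{1-\rho^2}{1-\nu^2\rho^{2d-2}}\le\frac2\Sigma,\qquad\frac{1-\nu^2}{1-\nu^2\rho^{2d-2}}\le1-\nu^2(1-\rho^2).$$
Since $n-1-a\le m+1$, the product of the two bounds is at most
\begin{equation}\label{eq:geom}
\ell^C2^m\,\Sigma^{-(n-1)/2}\big(1-\nu^2(1-\rho^2)\big)^{a/2}.
\end{equation}

Now condition on the first jets of $f$ at $x$ and $x'$. These are independent of $(H_0,H_0')$. If both points are seeds, then $H_0$ is positive definite on $V_z\cap\U$ and $H_0'$ is positive definite on $V_{z'}\cap\U$. Both spaces have dimension at least $m$. Let $\Theta$ be the conditional probability of this event. We must bound $\Theta/p^2$.

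We use Gaussian hypercontractivity \cite{Ja} in the following form. If two jointly Gaussian vectors have maximal correlation at most $r$, and $E,E'$ are events determined by the first and the second respectively, then
$$\PP(E\cap E')\le\big(\PP(E)\PP(E')\big)^{1/(1+r)}.$$

\emph{The case $d\to\infty$.} Take $r=|\rho|^{d-2}$. By \eqref{eq:pN}, $\Theta/p^2\le n^{Cm}p^{-2r/(1+r)}$. For large $d$ we have
$$\log\Sigma\ge\Big(1-\frac\e2\Big)\frac{2r}{1+r}\log d.$$
Indeed, if $r\ge d^{-\e/8}$, then $\Sigma\ge(d-1)r^2\ge d^{1-\e/2}$. Otherwise $\log\Sigma\ge\rho^2/2\ge\sqrt r/2\ge2r\log d$. By \eqref{eq:margin}, the product of $\Theta/p^2$ and \eqref{eq:geom} is therefore at most $\ell^Cn^{Cm}\Sigma^{-\e(n-1)/4}$.

\emph{The case of fixed $d$.} Choose $\theta_0>0$ so that $\Sigma\ge d^{1-\e/2}$ when $|\rho|\ge1-\theta_0$. For such $\rho$ we use $\Theta\le p_m\le n^{Cm}p$. By \eqref{eq:margin} the product is then at most $e^{-cn}$.

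For $|\rho|\le1-\theta_0$, the quantity \eqref{eq:geom} is at most $\ell^C2^me^{-cn\Phi}$. The exceptional event of Lemma \ref{lem:orth} is independent of $(\zeta,\zeta')$, and its probability is less than $p^2$. Outside this event, we restrict $H_0$ further to $V_1\cap V_z$. This space has dimension at least $m-n^{0.4}$, because $V_z\cap\U$ has codimension at most one in $\ker A_0$. Since $V_{z'}\cap\U\subset\ker A_0'$, the two restricted forms have maximal correlation at most $r=Cn^{-0.2}$. By \eqref{eq:pN},
$$\Theta/p^2\le n^{Cmn^{0.4}}p^{-2r}\le\exp(Cn^{0.9}\log n).$$

In both cases the proposition follows by integrating over the angles.
\end{proof}

\subsection{Approximation by a polynomial}
For a square integrable function $\psi$ of the coefficients of $f$, let $\psi_j$ be its component in the $j$-th Wiener chaos. Let $T_t\psi=\sum t^j\psi_j$ be the Ornstein--Uhlenbeck operator. Thus $\langle\psi,T_t\psi'\rangle=\EE\,\psi(f)\psi'(f_t)$, where $f_t=tf+\sqrt{1-t^2}\tilde f$ and $\tilde f$ is an independent copy of $f$. We identify the $j$-th chaos with symmetric tensors of order $j$, as in \cite{Ja}.

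\begin{prop}\label{prop:tail}
For $q=\lceil\ell^{1.02}\rceil$ and large $n$, we have $\sum_{j>q}\|Z_j\|^2\le e^{-c\ell}$.
\end{prop}

\begin{proof}
Let $J=\ell^{1.01}$ and $s=\lfloor c_1\ell\rfloor$, where $c_1>0$ is small. Consider the operator
$$\mathcal L=(1-T_{1-1/J})^s.$$
Its eigenvalue on the $j$-th chaos lies between $0$ and $(j/J)^s\le(s/J)^se^j$, and is at least $1/2$ for $j>q$. It therefore suffices to bound
$$\langle Z,\mathcal LZ\rangle=\iint\langle\phi_z,\mathcal L\phi_{z'}\rangle\,dz\,dz'.$$
Note that $\mathcal L$ is a combination of operators $T_t$, $0\le t\le1$, whose coefficients have total absolute value $2^s$.

Fix a small $\theta>0$. When $d\to\infty$, we call a pair \emph{far} if $|\rho|^d\le\theta$. When $d$ is fixed, we call it far if $|\rho|,|\nu|\le\theta$. All other pairs are \emph{near}.

\medskip
\noindent{\bf Step 1: near pairs.} Let $b=\lceil c_2\ell\rceil$. In the two cases respectively, put
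$$\kappa=(\rho^d/\theta)^{2b}\qquad\textrm{or}\qquad\kappa=(\rho/\theta)^{2b}+(\nu/\theta)^{2b}.$$
This is a nonnegative, positive definite kernel, and $\kappa\ge1$ on near pairs. By Schur's product theorem, $\iint\kappa\,\langle\phi_z,T_t\phi_{z'}\rangle$ is a power series in $t$ with nonnegative coefficients. So it is largest at $t=1$.

If $\kappa>2\cdot4^{-b}$, then $n\Phi\ge c\ell$ with $c$ depending on $\theta$. Also $\kappa\le2\theta^{-2b}$ everywhere. For small $c_2$, Proposition \ref{prop:pairs} thus bounds the integral by $e^{-c_3\ell}$ for some $c_3>0$. Since $\langle\phi_z,T_t\phi_{z'}\rangle\ge0$, near pairs contribute at most $2^se^{-c_3\ell}$. We take $c_1=c_3/2$.

\medskip
\noindent{\bf Step 2: far pairs, $d\to\infty$.} The second jets of $f$ at $x$ and $x'$ have maximal correlation at most
$$C|\rho|^{d-4}\big(1+d(1-\rho^2)\big)^2.$$
Indeed, expanding in the variables of $\U$ reduces this to binary forms of degrees $d$, $d-1$ and $d-2$, for which one differentiates the covariance. For small $\theta$ the bound is at most $1/6$.

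Write $\phi,\phi'$ for $\phi_z,\phi_{z'}$. We obtain $|\langle\phi_j,\phi'_j\rangle|\le6^{-j}\|\phi_j\|^2$. Since $e/6<1/2$,
\begin{equation}\label{eq:far}
|\langle\phi,\mathcal L\phi'\rangle|\le(s/J)^s\langle\phi,T_{1/2}\phi\rangle\le(s/J)^sC^n\|\chi\|^2\le e^{-c\ell\log\ell}.
\end{equation}
Here we used $\|\chi\|^2\le C/p\le e^\ell$. We also used $\langle\alpha,T_{1/2}\alpha\rangle\le C^n$, which holds because the Mehler kernel is at most $C^n$ on the support of $\alpha$.

\medskip
\noindent{\bf Step 3: far pairs, $d$ fixed.} The data at $z$ and $z'$ may now share some entries, so Step 2 does not apply. However, for small $\theta$ the following maximal correlations are at most $1/12$:
\begin{itemize}
\item[(i)] between $(u_z,\xi_z)$ and $(u_{z'},\xi_{z'})$;
\item[(ii)] between $\zeta'$ and all the data at $z$, and likewise with $z,z'$ exchanged.
\end{itemize}
Indeed, for $\rho=\nu=0$ the variables being compared are distinct coefficients of $f$. Rotating $x'$ and $\mu'$ by angles $O(\theta)$ changes the correlations by $O(d\theta)$.

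Split $\chi=\chi^{\rm lo}+\chi^{\rm hi}$ at chaos degree $q_0=n\sqrt{\log n}$. Consider the tensor $(\alpha\chi^{\rm lo})_j$. Decompose each of its slots into the space $\Xi$ spanned by $(u_z,\xi_z)$ and the orthogonal complement of $\Xi$. This gives at most $2^j$ orthogonal pieces, and each piece has at least $j-q_0$ slots in $\Xi$. The same holds at $z'$. When two pieces are paired, (i) applies in at least $j-2q_0$ slots. Therefore
$$\big|\big\langle(\alpha\chi^{\rm lo})_j,(\alpha'\chi'^{\rm lo})_j\big\rangle\big|\le2^j\,12^{2q_0-j}\|\phi_j\|^2.$$
As in \eqref{eq:far}, this gives $|\langle\alpha\chi^{\rm lo},\mathcal L(\alpha'\chi'^{\rm lo})\rangle|\le12^{2q_0}e^{-cn\log n}\le e^{-\ell}$.

By symmetry, it remains to show that for every constant $K$ and all large $n$
\begin{equation}\label{eq:hi}
|\langle\alpha\chi^{\rm hi},T_t(\alpha'\psi')\rangle|\le e^{-Kn}\qquad\textrm{for }0\le t\le1,\quad\psi'\in\{\chi',\chi'^{\rm lo}\}.
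\end{equation}

Let $\mathcal T$ be the operator $T_{1/2}$ acting only on the blocks $A_0$ and $H_0$. We evaluate unprimed quantities at $f$ and primed ones at $f_t$. Condition on all the data except $(A_0,H_0)$ and $(A_0',H_0')$. These two pairs have maximal correlation at most $1/2$. So the conditional expectation of $\chi^{\rm hi}\psi'$ has modulus at most $gg'$, where
$$g^2=\EE_{A_0,H_0}\big(\chi^{\rm hi}\,\mathcal T\chi^{\rm hi}\big),\qquad g'^2=\EE_{A_0',H_0'}(\psi'^2).$$
By (ii), the conditional expectation of $\alpha'$ given the data at $z$ is at most $C^n$, and likewise with $z,z'$ exchanged. Moreover $g$ is independent of $\alpha$, and $g'$ is independent of $\alpha'$. Hence the left side of \eqref{eq:hi} is at most
$$\big(\EE\,\alpha\alpha'g^2\big)^{1/2}\big(\EE\,\alpha\alpha'g'^2\big)^{1/2}\le C^n\|\chi\|\,\langle\chi^{\rm hi},\mathcal T\chi^{\rm hi}\rangle^{1/2}.$$
Since $\|\chi\|\le C^n$, the following claim implies \eqref{eq:hi} and completes the proof.

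\medskip
\noindent{\bf Claim:} for every $K$ and all large $n$, $\ \langle\chi^{\rm hi},\mathcal T\chi^{\rm hi}\rangle\le e^{-Kn}\|\chi\|^2$.
\medskip

Let $v\in x^\perp$ and $w\in\mu^\perp$ be the unit vectors along the projections of $x'$ and $\mu'$. On the space of pairs $(A,H)$, let $\Pi$ be the projection
$$\Pi(A,H)=(P_{w^\perp}AP_{v^\perp},\,P_{v^\perp}HP_{v^\perp}),$$
and put $E=1-\Pi/2$. On the $j$-th chaos, $\mathcal T$ acts as $E^{\otimes j}$.

The function $\chi$ is invariant under $O(x^\perp)\times O(\mu^\perp)$, so we may average over uniformly random $v$ and $w$. The averaged operator is self-adjoint. If $E_1,E_2,E_3$ are independent copies of $E$, it follows that
$$\|\EE E^{\otimes j}\|^3=\|\EE(E_1E_2E_3)^{\otimes j}\|\le\EE\|E_1E_2E_3\|^j.$$

Fix a small $\gamma>0$. Since $k\sim n$, outside an event of probability $(C\gamma)^{cn}$ both triples $(v_1,v_2,v_3)$ and $(w_1,w_2,w_3)$ have Gram determinant at least $\gamma$. In that case, take the dual basis of each triple in its span, and complete it by an orthonormal basis of the orthogonal complement. The condition numbers of the resulting bases are bounded in terms of $\gamma$.

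An entry of $A$ or $H$ in these bases has only two indices. So for some $r\in\{1,2,3\}$ neither index is $r$, and the entry is unchanged by $\Pi_r$. Hence $|y|\le C_\gamma\sum_r|\Pi_ry|$ for every $y=(A,H)$. Together with $|E_ry|^2=|y|^2-\frac34|\Pi_ry|^2$, this gives $\|E_1E_2E_3\|\le1-c_\gamma$.

Therefore, for $j>q_0$,
$$\|\EE E^{\otimes j}\|^3\le(1-c_\gamma)^{q_0}+(C\gamma)^{cn}.$$
We first choose $\gamma$ small, and then use $q_0/n\to\infty$. This proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:typical}}
Let $F=\sum_{j\le q}Z_j$, with $q$ as in Proposition \ref{prop:tail}. This is a polynomial of degree at most $q$ with $\EE F=1$. By Proposition \ref{prop:pairs}, $\EE F^2\le\EE Z^2\le e^S$.

Since $\sqrt{qS}\log q=O(\ell^{0.985}\log\ell)$, Proposition \ref{prop:poly} gives $|F|\ge\exp(-\ell^{0.99})$ with probability tending to one. By Proposition \ref{prop:tail} and Markov's inequality, $|Z-F|\le e^{-c\ell}$ with probability tending to one. Since $Z\ge0$, it follows that $Z\ge e^{-o(\ell)}$ with probability tending to one. Lemma \ref{lem:seeds} now proves Theorem \ref{thm:typical}, and with it Theorem C.\qed

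\end{document}
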